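\documentclass{amsart}
\usepackage{amssymb}
\newtheorem{thm}{Theorem}
\renewcommand{\thethm}{\Alph{thm}}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\numberwithin{equation}{section}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\tor}{tor}
\DeclareMathOperator{\ld}{ld}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\capa}{cap}
\DeclareMathOperator{\Stab}{Stab}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\End}{End}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\h}{\mathfrak h}

\begin{document}

\title{Homology torsion in finite covers of 3-manifolds attains the volume bound}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Every compact orientable irreducible 3-manifold $M$ with empty or toroidal boundary has a Benjamini--Schramm convergent tower of finite covers in which the torsion of first homology grows at the exponential rate $\vol(M)/6\pi$. This proves L\^e's conjecture for trace-convergent covers. We also show that every closed hyperbolic 3-manifold has a finite cover admitting an exhaustive tower of regular covers with exponential torsion growth. This gives the first finitely presented groups with exponential torsion growth in first homology along a residual normal chain.
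\end{abstract}

\maketitle

\section{Introduction}

The formulas of Fox and Mayberry--Murasugi, extended to homology spheres by Porti \cite{Po}, compute the order of the homology of abelian branched covers of links. In abelian covers this order grows at a rate governed by the Mahler measure of the Alexander polynomial \cite{SW,Le1}. Bergeron--Venkatesh \cite{BV}, L\"uck \cite{Lu2} and L\^e \cite{Le2} conjectured that, for covers approximating the universal cover, the rate is governed by hyperbolic volume.

Call $M$ \emph{admissible} if it is a compact connected orientable irreducible 3-manifold with empty or toroidal boundary. Let $\vol(M)$ be the total volume of its hyperbolic pieces, and let $G=\pi_1M$. For $\Gamma\le G$ of finite index, let $\tor\Gamma$ be the order of the torsion subgroup of $H_1(\Gamma;\Z)$. A sequence $(\Gamma_n)$ is \emph{trace convergent} if, for each $g\ne1$, the proportion of points of $G/\Gamma_n$ fixed by $g$ tends to $0$. For hyperbolic $M$, this is Benjamini--Schramm convergence of the covers to $\mathbb H^3$. L\^e \cite[Theorem 2]{Le2} proved that every such sequence satisfies
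\begin{equation}\label{upper}
\limsup_{n\to\infty}\frac{\log\tor\Gamma_n}{[G:\Gamma_n]}\le\frac{\vol(M)}{6\pi}.
\end{equation}
He conjectured that this bound is sharp for every $M$ \cite[Conjecture 1(b)]{Le2}, and even sharp among normal subgroups \cite[Conjecture 1(a)]{Le2}.

The best previous lower bounds are the following.
\begin{itemize}
\item Bergeron and Venkatesh \cite{BV} proved exponential growth for strongly acyclic coefficient systems, which exclude $\Z$.
\item Liu \cite{Li1} constructed exhaustive non-normal towers with exponential growth. They contain linearly many lifts of a fixed surface, so they are not trace convergent. Exhaustive non-normal towers can also have no torsion at all \cite{Guo}.
\item Liu \cite{Li2} and Hadari \cite{Ha} proved that pseudo-Anosov maps have virtual homological eigenvalues off the unit circle. This gives exponential growth in cyclic covers of a finite cover, at an uncontrolled rate.
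\end{itemize}
To our knowledge, no trace-convergent sequence with a positive growth rate was known for any 3-manifold; see \cite{Le2}. Whether any finitely presented group has exponential torsion growth in $H_1$ along a residual normal chain is recorded as open in \cite{Fru} and \cite[Question 1]{Ru}.

\begin{thm}\label{A}
Let $M$ be admissible. There is a chain $\Gamma_1\ge\Gamma_2\ge\cdots$ of finite-index subgroups of $G=\pi_1M$, eventually contained in every finite-index subgroup, such that
\[
\lim_{n\to\infty}\frac{\log\tor\Gamma_n}{[G:\Gamma_n]}=\frac{\vol(M)}{6\pi}.
\]
Such a chain is trace convergent, so L\^e's Conjecture 1(b) holds.
\end{thm}

\begin{thm}\label{B}
The fundamental group of every closed hyperbolic 3-manifold has a finite-index subgroup $G_1$ with a chain $N_1\ge N_2\ge\cdots$ of finite-index normal subgroups such that $\bigcap N_n=1$ and $\log\tor N_n\ge[G_1:N_n]$ for all $n$.
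\end{thm}

The subgroups in Theorem \ref{A} are not claimed to be normal, and Theorem \ref{B} does not give the sharp rate. We do not prove Conjecture 1(a), or anything about prescribed towers such as congruence towers.

For a complex matrix $X$ with eigenvalues $\lambda_i$, put $\mu(X)=\sum\log^+|\lambda_i|$. For a surface homeomorphism $f$, let $\mu(f)$ be this quantity for its action on $H_1$. Theorem \ref{A} follows from a quantitative form of Liu's theorem in \cite{Li2}.

\begin{thm}\label{C}
Let $M$ be a closed orientable hyperbolic 3-manifold fibering over the circle, and let $\epsilon>0$. There is a finite cover $M'$ whose monodromy $f'$ satisfies $\mu(f')\ge(\frac1{6\pi}-\epsilon)\vol(M')$.
\end{thm}

\subsection*{Method}
The number $\vol(M)/6\pi$ is the logarithm of a Fuglede--Kadison determinant. The usual obstacle is that a few tiny singular values can ruin the corresponding determinant in a finite cover. We do not estimate them. Instead we split $G$ over a quasiconvex subgroup $C$, take many copies of a finite cover, and reglue them along $C$. By invariant theory, the determinant of the best regluing is bounded below by a \emph{capacity}, in the spirit of operator scaling \cite{Gu} (Section \ref{s:glue}). Unlike determinants, capacities do not drop below the limiting value, provided the images of certain conjugates of $C$ have bounded intersections (Section \ref{s:cap}). Cube complexes provide such finite quotients (Section \ref{s:quot}). Our use of Markov graphs and their polytopes of cycles follows \cite{Fr,Li2,Ha}.

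\section{Preliminaries}

\subsection*{Determinants}
Let $X$ belong to a von Neumann algebra with a finite faithful normal trace $\tau$, not necessarily normalized. Put
\[
\ld X=\tau\log|X|,\qquad \ell(X)=\tau\log^+|X|,\qquad J(X)=\int_{|z|=1}\ld(1-zX)\,dz .
\]
Integrals over compact groups and their cosets use Haar probability measure. The logarithmic Fuglede--Kadison determinant $\ld$ is additive on products. The number $J(X)$ is the integral of $\log^+|\lambda|$ against the Brown measure of $X$, and \cite{Br} gives:
\begin{enumerate}
\item[(J1)] $0\le J(X)\le\ell(X)$, $\;J(X^k)=kJ(X)$, and $J(X/2)\ge J(X)-\tau(1)\log2$.
\item[(J2)] If $X$ is block triangular with diagonal blocks $X_i$, then $J(X)=\sum J(X_i)$.
\end{enumerate}
Let $\rk X$ be the trace of the range projection of $X$. In finite dimensions, the standard singular value inequalities give
\begin{equation}\label{sv}
\begin{gathered}
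\ell(XX')\le\ell(X)+\ell(X'),\qquad |\ell(X)-\ell(X')|\le\tau(1)\|X-X'\|,\\
\ell(X)\le\ell(X')+\rk(X-X')\log^+\|X\|.
\end{gathered}
\end{equation}
For $r\times r$ matrices over a group algebra we use the regular representation and its canonical trace, with $\tau(1)=r$. The sum of the absolute values of all coefficients is denoted by $\|\cdot\|_1$. It bounds the operator norm in every unitary representation.

\subsection*{Groups}
Let $G$ be the fundamental group of a closed hyperbolic 3-manifold. We use the following results; \cite{AFW} is a general reference.
\begin{enumerate}
\item[(G1)] $G$ acts freely and cocompactly on a CAT(0) cube complex \cite{BW}.
\item[(G2)] $G$ is virtually fibered and virtually RFRS \cite{Ag1,Ag2}. A group $G_0$ is RFRS if it has a chain of finite-index normal subgroups $G_i$, with trivial intersection, such that $G_{i+1}\supset\ker(G_i\to H_1(G_i;\mathbb Q))$.
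\item[(G3)] Quasiconvex subgroups are virtual retracts \cite{Ag2,HW}. Finite products of their cosets are closed in the profinite topology \cite{Mi}.
\item[(G4)] If $C$ is quasiconvex, then $C\cap gCg^{-1}=1$ for all $g$ outside finitely many double cosets $CgC$ \cite{GMRS}.
\end{enumerate}

\subsection*{Cyclic covers}
If $M_n$ is the mapping torus of $f^n$, for a homeomorphism $f$ of a compact orientable surface, then by \cite[Theorem 3]{Le1}
\begin{equation}\label{cyclic}
\lim_{n\to\infty}\tfrac1n\log\tor\pi_1M_n=\mu(f).
\end{equation}

\section{The Markov graph}\label{s:markov}

Let $M$ be as in Theorem \ref{C}, with pseudo-Anosov monodromy $f:\Sigma\to\Sigma$ and fibered class $\phi:G\to\Z$. Choose a Markov partition whose unstable boundary is a disjoint union of stars centered at the singularities \cite{FLP}. Its transition graph $D$ has a vertex for each of the $d$ rectangles, and an edge $i\to j$ for each crossing of $f(R_i)$ over $R_j$. The graph is strongly connected, and its adjacency matrix has spectral radius $\lambda>1$. A \emph{cycle} will mean a closed directed path.

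Flow segments give a map $D\to M$, and $\phi(\gamma)$ equals the length $|\gamma|$ for every cycle $\gamma$. Let $\tilde D$ be the pullback of $D$ to $\mathbb H^3$, and choose a lift $\tilde v$ of each vertex $v$. An edge $e:v\to v'$ lifts to an edge from $\tilde v$ to $g_e\tilde v'$, and we call $g_e\in G$ its \emph{label}. Orient the unstable direction in each rectangle, and let $\epsilon_e=\pm1$ record whether the crossing preserves it. Define $T\in M_d(\Z G)$ by
\[
T_{vv'}=\sum_{e:v\to v'}\epsilon_eg_e .
\]
Changing the lifts conjugates $T$ by a diagonal matrix of group elements. For $|z|=1$, the trace-preserving automorphism $g\mapsto z^{\phi(g)}g$ takes $T$ to a unitary conjugate of $zT$. Hence
\begin{equation}\label{gauge}
\ld(1-cT)=J(cT)\qquad(c\in\C).
\end{equation}
When passing to a finite cover we pull back $D$ and $\phi$, so $d$ is multiplied by the degree.

A \emph{boundary class} is a primitive $\psi\in H^1(M;\Z)$ that is nonnegative on all cycles of $D$ and vanishes on at least one. The next lemma collects standard facts.

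\begin{lemma}\label{markov}
The following hold for $M$ and for its finite covers.
\begin{enumerate}
\item If $\pi$ is the permutation representation of a connected finite cover with monodromy $f'$, then $\mu(\pi(T))=\mu(f')$.
\item $J(T)=\vol(M)/6\pi$.
\item Directed paths in $\tilde D$ are uniform quasigeodesics and are determined by their endpoints.
\item If $\psi$ is a boundary class, every finitely generated subgroup of $\ker\psi$ is quasiconvex.
\end{enumerate}
\end{lemma}

\begin{proof}
Cut $\Sigma$ open along the unstable stars and collapse stable segments. This gives a spine of $\Sigma$ minus its singularities, with one edge per rectangle. The map $f$ induces a graph map, whose mapping torus is homotopy equivalent to the complement $M^\circ$ of the singular orbits. Its chain map over $\Z G$ is $T$ on edges. On vertices it is a matrix $T_V$ with a single group element in each row.

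(1) In a finite cover, the eigenvalues on $0$-chains and on puncture classes are zero or roots of unity. They therefore do not contribute to $\mu$. If the lifted fiber is disconnected, its components are permuted cyclically, and passing to the first return map leaves $\mu$ unchanged.

(2) Elementary operations reduce $1-T_V$ to a diagonal matrix with entries $1$ or $1-g$, where $g$ has infinite order. So $\ld(1-T_V)=0$, and the $L^2$-torsion of $M^\circ$ with coefficients in $\ell^2G$ is $-\ld(1-T)$. The filling solid tori and their boundaries have infinite image in $G$ and contribute zero to the sum formula. The $L^2$-torsion of $M$ is $-\vol(M)/6\pi$; see \cite[Chapters 3 and 4]{Lu1} for these facts. Now apply \eqref{gauge}.

(3) The height function given by the fibration is Lipschitz and increases by one along each edge, so directed paths are quasigeodesics. Paths between two lifted rectangles count the crossings of the second rectangle by the image of an unstable segment of the first. In $\tilde\Sigma$, a leaf crosses a rectangle at most once.

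(4) By Fried's theorems (\cite{Fr} and \cite[Expos\'e 14]{FLP}), the open fibered cone of $\phi$ consists of the classes positive on all cycles. So $\psi$ lies on its boundary, and is not fibered, by Thurston's theory of fibered faces. By tameness and the covering theorem, a finitely generated subgroup that is not quasiconvex is a virtual fiber group \cite{AFW}. If $\ker\psi$ contained one, it would be finitely generated, and $\psi$ would be fibered by Stallings' theorem.
\end{proof}

\subsection*{The splitting associated with a boundary class}
Let $\psi$ be a boundary class, and choose $t\in G$ with $\psi(t)=1$. Integer edge weights that are nonnegative on cycles become nonnegative on edges after adding an integer coboundary. So we may choose the vertex lifts so that $\psi(g_e)\ge0$ for all $e$. Let $D^0$ be the subgraph of edges with $\psi(g_e)=0$. Its cycles are exactly the cycles on which $\psi$ vanishes.

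Subdivide each edge with $\psi(g_e)=n\ge2$ into $n$ edges labelled $g_et^{1-n},t,\dots,t$. There is then an HNN splitting
\begin{equation}\label{hnn}
G=\langle H,t\mid t^{-1}ct=\alpha(c),\ c\in C\rangle,\qquad C\le H\le\ker\psi,
\end{equation}
with $C$ infinite and quasiconvex, such that all labels lie in $C\cup Ct$.

Indeed, following \cite{BS}, take a finite presentation of $G$ on $t$ and elements $a_i\in\ker\psi$. Include among the $a_i$ the finitely many elements required to lie in $C$. After conjugation, the relators are words in the $t^{-j}a_it^j$ with $0\le j\le n$, for some $n\ge1$. Let $H$ be generated by these elements, and $C$ by those with $j<n$. This gives \eqref{hnn}, and $C$ is quasiconvex by Lemma \ref{markov}(4).

\begin{lemma}\label{entropy}
After passing to a finite cover, there is a boundary class, positive on some cycle, for which the adjacency matrix of $D^0$ has spectral radius less than $2$.
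\end{lemma}

\begin{proof}
Assume that $G=G_0$ is RFRS, with chain $G_i$, covers $M_i$ and graphs $D_i$. Choose $R$ with $d^{1/R}<\min(2,\lambda)$. Choose $n$ so that every closed edge path of length $2R$ in $D_n$, directed or not, is null-homotopic in $M_n$.

Let $P_i\subset H_1(M_i;\mathbb R)$ be the convex hull of the normalized classes $[\gamma]/|\gamma|$ of cycles of $D_i$. It is a rational polytope in the hyperplane $\phi=1$. The maps $P_{i+1}\to P_i$ are onto, so we can choose vertices $v_i$ of $P_i$ with $v_{i+1}\mapsto v_i$. Choose an integral class $\psi$ on $M_n$ that vanishes at $v_n$ and is positive on the rest of $P_n$.

Let $E\subset D_n$ be a strongly connected subgraph all of whose cycles have $\psi=0$, and let $E_i$ be its image in $D_i$. A cycle through all edges of $E$ projects to a strictly positive circulation on $E_i$ with normalized class $v_i$. Any cycle of $E_i$ occurs with positive weight in some decomposition of this circulation into cycles. Since $v_i$ is extremal, every cycle of $E_i$ has normalized class $v_i$.

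Let $p,p'$ be directed paths of length $R$ in $E$ with the same start, whose images in $D_0$ have the same end. Suppose that their images in $D_i$ have the same end. Closing both up by one directed path in $E_i$ gives cycles of equal length and equal normalized class. So the loop formed by the two images is rationally null-homologous in $M_i$. By the RFRS condition, the images in $D_{i+1}$ also have the same end.

By induction, $p$ and $p'$ have the same end in $D_n$. They are then homotopic in $M_n$, so they are equal by Lemma \ref{markov}(3). Thus at most $d$ paths of length $R$ in $E$ start at any given vertex, and $E$ has spectral radius at most $d^{1/R}$. Since $D_n$ has spectral radius $\lambda$, the class $\psi$ is positive on some cycle. Rescale it to be primitive.
\end{proof}

\section{Finite quotients with bounded intersections}\label{s:quot}

A sequence of finite quotients $\theta_n:G\to Q_n$ is \emph{residual} if the kernels are nested and have trivial intersection.

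\begin{proposition}\label{quot}
Let $G$ be a closed hyperbolic 3-manifold group and $C$ a quasiconvex subgroup. Let $S$ be a finite set of elements $g$ with $C\cap gCg^{-1}=1$. There are a residual sequence $\theta_n$ and a constant $K$ such that
\[
|\theta_n(C)\cap\theta_n(gCg^{-1})|\le K\qquad\text{for all $n$ and all $g\in S$.}
\]
\end{proposition}

\begin{proof}
We combine the hyperplane labelling of \cite{HW} with a proximity relation like that of \cite{Ag2}. Let $\mathcal X$ be the cube complex in (G1), with base vertex $x$. The distance between two hyperplanes means the edge-path distance between their carriers. Carriers are convex, and their stabilizers are quasiconvex. Throughout, $(A,A')$ ranges over the pairs $(C,gCg^{-1})$ with $g\in S$.

Let $\mathcal H_A$ be the set of hyperplanes separating two points of $Ax$. It consists of finitely many $A$-orbits. The limit sets of $A$ and $A'$ are disjoint, so all geodesics from $Ax$ to $A'x$ meet a fixed ball. By convexity and local finiteness, $\mathcal H_A\cap\mathcal H_{A'}$ is finite. Choose $R$ bounding the distance between any two of its members, for all the pairs.

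There is $R'>R$ with the following property:
\begin{itemize}
\item[$(*)$] An edge path from the carrier of $\h$ to a vertex at distance at least $R'$ from it crosses a hyperplane $\h'$ with $R<d(\h,\h')\le R'$.
\end{itemize}
Indeed, the path contains a vertex at distance exactly $R'$. This vertex is separated from the carrier by $R'$ hyperplanes. By Dilworth's theorem, at least $R'/\dim\mathcal X$ of them form a nested chain. Take the last member of that chain.

\emph{Two finite-index subgroups.} There are finitely many orbits of pairs of hyperplanes at distance at most $R'$. For each pair, the set $\{g:d(\h,g\h')\le R'\}$ is a finite union of double cosets of the stabilizers. By (G3), there is a finite-index $G_1\lhd G$ such that
\begin{equation}\label{G1}
g\in G_1,\quad d(\h,\h')\le R',\quad d(\h,g\h')\le R'
\ \Longrightarrow\ g\in\Stab(\h)\Stab(\h').
\end{equation}
In that situation $d(\h,g\h')=d(\h,\h')$, and if $\h'=\h$ then $g\h=\h$.

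Let $\mathcal H'=\mathcal H_A\setminus G_1(\mathcal H_A\cap\mathcal H_{A'})$. This is a finite union of $(A\cap G_1)$-orbits, disjoint from $\mathcal H_{A'}$. The set $\{g:g\mathcal H'\cap\mathcal H_{A'}\ne\emptyset\}$ therefore omits $1$, and it is a finite union of sets $A'g_0\Stab(\h)(A\cap G_1)$. By (G3), there is a finite-index $G_2\lhd G$, contained in $G_1$, that misses this set for each pair. Thus
\begin{equation}\label{G2}
\mathcal H_A\cap G_2\mathcal H_{A'}\subset G_1(\mathcal H_A\cap\mathcal H_{A'}).
\end{equation}

\emph{An embedding.} Let $W$ be the right-angled Coxeter group with one generator $[\h]$ for each $G_2$-orbit of hyperplanes, in which $[\h]$ and $[\h']$ commute when $d(\h,g\h')\le R$ for some $g\in G_1$. The group $G/G_2$ acts on $W$ by permuting generators. Read the hyperplanes crossed by a path from $x$ to $gx$. Crossing hyperplanes give commuting generators, so this defines an element $\iota(g)\in W$ and a homomorphism
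\[
G\to W\rtimes G/G_2,\qquad g\mapsto(\iota(g),gG_2).
\]

This homomorphism is injective. Suppose that a letter $[\h]$ occurs twice along a geodesic. The two hyperplanes are distinct, so they are more than $R'$ apart by \eqref{G1}. Between them, the geodesic crosses a hyperplane $\h'$ as in $(*)$. By \eqref{G1}, the letter $[\h']$ is different from $[\h]$ and does not commute with it. So the word is reduced, by Tits' solution of the word problem.

\emph{The quotients.} Let $W_n$ be the intersection of the kernels of all homomorphisms from $W$ to the symmetric group $S_n$. These subgroups are fully invariant and nested, have finite index, and have trivial intersection. Let $Q_n$ be the image of $G$ in $(W/W_n)\rtimes G/G_2$. This gives a residual sequence.

Let $I_A$ be the set of letters represented in $\mathcal H_A$. Suppose that $y\in\theta_n(A)\cap\theta_n(A')$ is trivial in $G/G_2$. Then $y\in W/W_n$ is represented both by a word in $I_A$ and by a word in $I_{A'}$. The endomorphism of $W$ killing all letters outside $I_A$ descends to $W/W_n$ and fixes $y$. So $y$ is represented by a word in $I_A\cap I_{A'}$. These letters commute pairwise, by \eqref{G2} and the choice of $R$. The intersection therefore has order at most $[G:G_2]\,2^{|I_A|}$.
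\end{proof}

\section{A lower bound for capacity}\label{s:cap}

For finite groups $\bar C\le Q$ and $Y\in M_r(\C Q)$, define
\[
\capa(Y;\bar C)=\inf\{\ell(a^{-1}Ya):a\in GL_r(\C\bar C)\}.
\]

\begin{proposition}\label{cap}
Let $\theta_n:G\to Q_n$ be a residual sequence, let $C\le G$ be infinite, and put $C_n=\theta_n(C)$. Let $Y=Y'+Y''\in M_r(\ell^1G)$, with $Y'$ finitely supported. Suppose that $|C_n\cap\theta_n(gCg^{-1})|\le K$ for all $n$ and all $g$ in the support of $Y'$. Then
\[
\liminf_{n\to\infty}\capa(\theta_nY;C_n)\ge J(Y)-r\|Y''\|_1.
\]
\end{proposition}

\begin{proof}
It suffices to prove the inequality for the limit along an arbitrary nonprincipal ultrafilter. All limits and $o(1)$ terms refer to this ultrafilter. Put $Y_n=\theta_nY$. By polar decomposition, there are self-adjoint $h_n\in M_r(\C C_n)$ such that $Z_n=e^{-h_n}Y_ne^{h_n}$ satisfies
\[
\ell(Z_n)\le\capa(Y_n;C_n)+1/n.
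\]
In particular $\ell(Z_n)\le L$ for a constant $L$.

\emph{Step 1: dividing the spectrum of $h_n$.} Diagonalize $h_n$ by orthogonal minimal projections of $M_r(\C C_n)$, listed in order of increasing eigenvalue. Each has trace at most $|C_n|^{-1/2}\to0$. For $0\le s<r$, let $P_n(s)$ be the largest initial sum with trace at most $s$, and let $\eta_n(s)$ be the next eigenvalue. Put $P_n(r)=1$. Then $\tau P_n(s)\to s$. Moreover $h_n\le\eta_n(s)$ on the range of $P_n(s)$, and $h_n\ge\eta_n(s)$ on its complement.

Call $s,s'\in(0,r)$ equivalent if $\lim|\eta_n(s)-\eta_n(s')|<\infty$. The classes are intervals. Let $\Omega\subset[0,r]$ be the closed set of points not interior to a class. Fix $\delta>0$. In each interval $[j\delta,(j+1)\delta]$ meeting $\Omega$, mark the first and last points of $\Omega$. This gives points $0=s_0<\dots<s_a=r$ of $\Omega$. Call $i$ \emph{short} if $s_i-s_{i-1}\le\delta$, and \emph{long} otherwise. If $i$ is long, then $(s_{i-1},s_i)$ lies in a single class. Put $p_i=P_n(s_i)-P_n(s_{i-1})$, suppressing $n$.

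\emph{Step 2: triangularity.} Call a sequence of matrices \emph{negligible} if it is the sum of one with norm $o(1)$ and one with rank $o(1)$. Let $s=s_i$ with $0<i<a$, and let $\kappa>0$ be small. Since $s\in\Omega$,
\[
\Delta_n:=\eta_n(s+\kappa)-\eta_n(s-\kappa)\to\infty .
\]
The matrix $(1-P_n(s+\kappa))Z_nP_n(s-\kappa)$ has norm at most $e^{-\Delta_n}\|Y\|_1$. Since $\ell(Z_n)\le L$, the matrix $Z_n$ is within rank $\kappa$ of a matrix of norm at most $e^{L/\kappa}$. Hence $P_n(s-\kappa)Y_n(1-P_n(s+\kappa))$ is within rank $\kappa$ of a matrix of norm at most $e^{L/\kappa-\Delta_n}$. As $\kappa$ is arbitrary, both
\[
(1-P_n(s))Z_nP_n(s)\qquad\text{and}\qquad P_n(s)Y_n(1-P_n(s))
\]
are negligible.

The bounded sequence $(Y_n)$ defines an element of the tracial ultraproduct with the same $*$-distribution as $Y$. We have shown that this element is block triangular. Let $y_i=(p_iY_np_i)_n$ be its diagonal blocks. By (J2),
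\begin{equation}\label{sumJ}
J(Y)=\sum_iJ(y_i).
\end{equation}

Next write $(1-P_n(s_i))Z_np_i=X_i'+X_i''$, with $\|X_i'\|\to0$ and $\rk X_i''\to0$. Let $q_i\le p_i$ project onto the intersection of $\ker X_i''$ with the range of $p_i$, and put $q=\sum q_i$. Then $Z_nq$ is within norm $o(1)$ of a block triangular matrix $Z_n'$ with diagonal blocks $A_i=p_iZ_nq_i$. Also $\rk(A_i-p_iZ_np_i)\to0$. Choose a block diagonal unitary $v$ with $vA_i=|A_i|$. By (J1), (J2) and \eqref{sv},
\begin{equation}\label{sumA}
\sum_i\ell(A_i)=J(vZ_n')\le\ell(Z_n')\le\ell(Z_n)+o(1).
\end{equation}

\emph{Step 3: long blocks.} Let $i$ be long, and fix a small $\kappa>0$. After subtracting a scalar, $h_np_i$ agrees up to rank $2\kappa+o(1)$ with a self-adjoint $h_n'$ of norm at most some $R=R(\kappa)$. For fixed $k$, the matrix
\[
(p_iY_np_i)^k=e^{h_n}(p_iZ_np_i)^ke^{-h_n}
\]
therefore differs from $e^{h_n'}A_i^ke^{-h_n'}$ by rank at most $4\kappa+o(1)$. By (J1) and \eqref{sv},
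\[
kJ(y_i)\le\ell(y_i^k)\le k\lim\ell(A_i)+2Rr+4\kappa k\log^+\|Y\|_1.
\]
Divide by $k$, let $k\to\infty$, and then let $\kappa\to0$. This gives $J(y_i)\le\lim\ell(A_i)$. By \eqref{sumA},
\begin{equation}\label{long}
\sum_{i\text{ long}}J(y_i)\le\lim\ell(Z_n).
\end{equation}

\emph{Step 4: short blocks.} Write $\|X\|_2^2=\tau(X^*X)$. Let $p=(p_{bc})\in M_r(\C C_n)$ be a projection and $E_{bc}$ a matrix unit. Let $g\in Q_n$ be the image of an element of the support of $Y'$. Then
\[
\|p\,E_{bc}g\,p\|_2^2=\tau(p_{bb}\,g\,p_{cc}\,g^{-1})\le K\tau(p)^2 .
\]
Indeed, the middle expression is a sum of products of two coefficients, indexed by $C_n\cap gC_ng^{-1}$, and each coefficient of a positive element is bounded by its trace.

The blocks are orthogonal, and $\sum_{i\text{ short}}\tau(p_i)^2\le r\delta+o(1)$. Hence
\[
\lim\Bigl\|\sum_{i\text{ short}}p_i\theta_n(Y')p_i\Bigr\|_2\le\sqrt{Kr\delta}\,\|Y'\|_1 .
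\]
Using $J(X)\le\ell(X)\le\tau|X|$ and $\tau|X|\le\sqrt r\,\|X\|_2$, we obtain
\[
\sum_{i\text{ short}}J(y_i)\le r\sqrt{K\delta}\,\|Y'\|_1+r\|Y''\|_1 .
\]
Combine this with \eqref{sumJ} and \eqref{long}, and let $\delta\to0$.
\end{proof}

\section{Realizing capacity by regluing}\label{s:glue}

Let $\bar C\le Q$ be finite groups, and let $M_r(\C Q)$ act on $V=(\C Q)^r$ on the left. Decompose $V=\bigoplus_jV_j$ according to the cosets $j\in\bar C\backslash Q$. Let $\mathcal U_m$ be the compact group of operators
\[
u=\bigoplus_j1_{V_j}\otimes u_j\quad\text{on }V\otimes\C^m,
\]
where each $u_j$ is a unitary monomial matrix. These operators commute with $M_r(\C\bar C)\otimes1$. On a connected component of $\mathcal U_m$, the underlying permutations are fixed and the nonzero entries $w=(w_{j,i})$ range over a torus.

\begin{proposition}\label{glue}
For every $Y\in M_r(\C Q)$, there are $m\ge1$ and a component $\{u_w\}$ of $\mathcal U_m$ such that
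\[
\frac1{m|Q|}\int\log|\det(1-u_w(Y\otimes1))|\,dw\ \ge\ \capa(Y;\bar C)-2r.
\]
\end{proposition}

We use the following result of Franks and Walter \cite[Proposition 3.1]{FW}, which also follows from work of Zhang \cite{Zh}. Let a compact connected Lie group $\mathsf K$ act unitarily on a finite-dimensional space. Suppose that $\langle\xi v,v\rangle=0$ for all $\xi$ in its Lie algebra. If $\Pi_m$ is the orthogonal projection onto the $\mathsf K$-invariants in the $m$th tensor power, then
\begin{equation}\label{FW}
\limsup_{m\to\infty}\|\Pi_mv^{\otimes m}\|^{1/m}=\|v\|.
\end{equation}

\begin{proof}[Proof of Proposition \ref{glue}]
\emph{Step 1: balancing.} The proper function $X\mapsto\tau\log(1+X^*X)$ attains a minimum on the closure of the $GL_r(\C\bar C)$-conjugacy class of $Y$. Let $X$ be a minimizer. By continuity, $\det(1-u(X\otimes1))=\det(1-u(Y\otimes1))$ for all $u\in\mathcal U_m$, and
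\begin{equation}\label{norm}
\tfrac12\log\det(1+X^*X)\ge|Q|\,\ell(X)\ge|Q|\capa(Y;\bar C).
\end{equation}
Differentiating along $e^{-sh}Xe^{sh}$ gives
\[
\tau\bigl(h[(1+XX^*)^{-1}-(1+X^*X)^{-1}]\bigr)=0
\]
for every self-adjoint $h\in M_r(\C\bar C)$. So $(1+XX^*)^{-1}$ and $(1+X^*X)^{-1}$ have the same coefficients on $\bar C$. Equivalently, they have the same compression to each $V_j$.

\emph{Step 2: the exterior algebra.} Identify $\bigwedge V$ with $\bigotimes_j\bigwedge V_j$. Let
\[
\textstyle\mathsf K=\prod_{j,a}U(\bigwedge^aV_j)
\]
act by conjugation on $\End(\bigwedge V)$, with the Hilbert--Schmidt norm. Put $v=\bigwedge X$, so that $\|v\|^2=\det(1+X^*X)$.

We claim that $v$ satisfies the hypothesis of \eqref{FW}. We must show that $\Tr(\xi\bigwedge(XX^*))=\Tr(\xi\bigwedge(X^*X))$ for every degree-preserving operator $\xi$ on one factor $\bigwedge V_j$. The signs caused by moving this factor to the front commute with $\xi$. It therefore suffices to compare partial traces over $\bigwedge V_j^\perp$.

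Write a positive operator $P$ in blocks for $V_j\oplus V_j^\perp$, and put
\[
S=P_{11}-P_{12}(1+P_{22})^{-1}P_{21}.
\]
Let $I,I'$ be sets of basis vectors of $V_j$ of equal size. Summing over sets $L$ of basis vectors of $V_j^\perp$ gives
\[
\sum_L\det P_{I\cup L,\,I'\cup L}
=\det\begin{pmatrix}P_{II'}&P_{I2}\\P_{2I'}&1+P_{22}\end{pmatrix}
=\det(1+P_{22})\det S_{II'} .
\]
So the partial trace of $\bigwedge P$ is $\frac{\det(1+P)}{\det(1+S)}\bigwedge S$. Moreover, $(1+S)^{-1}$ is the compression of $(1+P)^{-1}$ to $V_j$. By Step 1, the choices $P=XX^*$ and $P=X^*X$ give the same partial trace. This proves the claim.

\emph{Step 3: permutations span the invariants.} Identify $\bigwedge(V\otimes\C^m)$ with $(\bigwedge V)^{\otimes m}$, so that $\bigwedge(X\otimes1)=v^{\otimes m}$. This space has $m$ tensor factors $\bigwedge V_j$ for each $j$, and is graded by their degrees $(a_{j,i})$.

A diagonal element of $\mathcal U_m$ acts on each graded piece by the character $\prod w_{j,i}^{a_{j,i}}$. A permutation in $\mathcal U_m$ permutes the factors with the same $j$, up to a sign depending only on the degrees. Hence the span of $\{\bigwedge u:u\in\mathcal U_m\}$ is the algebra generated by the projections onto the graded pieces and by these permutations of factors. By Schur--Weyl duality, this algebra is the commutant of $\mathsf K$, which is the range of $\Pi_m$.

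Now $\det(1+u(X\otimes1))=\Tr((\bigwedge u)v^{\otimes m})$. Let $\Pi_\sigma$ be the component of $\Pi_m$ belonging to an irreducible representation $\sigma$ of $\mathcal U_m$, of dimension $d_\sigma$ and multiplicity $n_\sigma\ge1$. Schur orthogonality gives
\[
\int_{\mathcal U_m}|\det(1+u(X\otimes1))|^2du
=\sum_\sigma\frac{n_\sigma}{d_\sigma}\|\Pi_\sigma v^{\otimes m}\|^2
\ge2^{-m\dim V}\|\Pi_mv^{\otimes m}\|^2 .
\]
Since $-1\in\mathcal U_m$, on some component the polynomial $\Phi(w)=\det(1-u_w(X\otimes1))$ satisfies $\max|\Phi|\ge2^{-m\dim V/2}\|\Pi_mv^{\otimes m}\|$.

The degrees of $\Phi$ in its separate variables sum to at most $m\dim V$. Mahler's coefficient inequality therefore gives
\[
\int\log|\Phi|\ \ge\ \log\max|\Phi|-m\dim V\log2
\ \ge\ \log\|\Pi_mv^{\otimes m}\|-\tfrac32mr|Q|\log2 .
\]
As $\frac32\log2<2$, the proposition follows from \eqref{FW} and \eqref{norm}.
\end{proof}

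\section{Proof of Theorem \ref{C}}

Let $\Lambda(M)$ be the supremum of $\mu(f')/[M':M]$ over connected finite covers $M'$. By Lemma \ref{markov}(1), we have $\Lambda(M)\ge\mu(\pi(T))/\dim\pi$ for every finite permutation representation $\pi$, transitive or not. We shall prove
\begin{equation}\label{main}
\Lambda(M)\ge\frac{\vol(M)}{6\pi}-d\log3 .
\end{equation}
This suffices. The same $d$ rectangles form a Markov partition for $f^n$. Applying \eqref{main} to its mapping torus gives $n\Lambda(M)\ge n\vol(M)/6\pi-d\log3$, and we let $n\to\infty$.

The inequality \eqref{main} for a finite cover, with the pulled-back graph, implies it for $M$. So we may assume that $\psi$ is as in Lemma \ref{entropy}, with splitting \eqref{hnn}.

\emph{The transfer matrix.} In the subdivided graph, give the first segment of each edge $e$ the coefficient $\epsilon_e/2$, and any further segments the coefficient $1$. The resulting matrix is $T_0+T_1t$, with $T_0,T_1\in M_r(\C C)$ for some $r$. Elementary operations turn $1-T_0-T_1t$ into $(1-T/2)\oplus1$.

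The matrix $T_0$ is supported on $D^0$, with coefficient $\pm\frac12$ on each edge. By Lemma \ref{entropy}, $\|T_0^j\|_1$ decays exponentially. We can therefore define
\[
B=(1-T_0)^{-1}T_1t\in M_r(\ell^1C)\,t,\qquad 1-T_0-T_1t=(1-T_0)(1-B).
\]
The automorphisms $g\mapsto z^{\psi(g)}g$ show that $\ld(1-B)=J(B)$. By \eqref{gauge}, (J1) and Lemma \ref{markov}(2),
\begin{equation}\label{L2}
\ld(1-T_0)+J(B)=J(T/2)\ge\frac{\vol(M)}{6\pi}-d\log2 .
\end{equation}

\emph{A finite quotient.} The class $\psi$ is constant on double cosets of $C$. By (G4), if $k$ is large then $C\cap gCg^{-1}=1$ whenever $\psi(g)=k$. Fix such a $k$. The matrix $B^k$ is supported on $\psi^{-1}(k)$. Write it as $Y'+Y''$, where $Y'$ is its restriction to a finite set and $\|Y''\|_1<1$. Apply Proposition \ref{quot} to the support of $Y'$, and then apply Proposition \ref{cap}. For large $n$,
\[
\capa(\theta_nB^k;\theta_nC)\ge kJ(B)-r .
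\]
Also, by dominated convergence,
\[
\ld\theta_n(1-T_0)=-\operatorname{Re}\sum_{j\ge1}\frac{\tau(\theta_nT_0^j)}j\longrightarrow\ld(1-T_0).
\]
Fix a large $n$ for which the error here is at most $1/k$, and write $\theta:G\to Q$ for $\theta_n$. Let $m$ and $u_w$ be given by Proposition \ref{glue} for $\theta(B^k)$.

\emph{Regluing.} We also regard $u_w$ as an operator on $\C Q\otimes\C^m$. On the sum of $k$ copies of this space, let $U_w$ be the block cyclic shift with blocks $1,\dots,1,u_w$. It commutes with $\theta(C)\otimes1$. By \eqref{hnn}, the formulas
\[
\pi_w(h)=\theta(h)\otimes1\quad(h\in H),\qquad \pi_w(t)=U_w(\theta(t)\otimes1)
\]
define a unitary representation of $G$ of dimension $\Delta=|Q|mk$. We have $\pi_w(B)=U_w(\theta(B)\otimes1)$, so
\[
\det(1-\pi_w(T)/2)=\det\bigl(\theta(1-T_0)\bigr)^{mk}\,\det\bigl(1-u_w(\theta(B^k)\otimes1)\bigr).
\]
For every $\zeta\in\C$ we have $|1-\zeta/2|\le\frac32\max(1,|\zeta|)$. Apply this to the $d\Delta$ eigenvalues of $\pi_w(T)$, and use the preceding estimates and \eqref{L2}:
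\begin{align*}
\frac1\Delta\int\mu(\pi_w(T))\,dw
&\ge\ld(1-T_0)-\frac1k+\frac{kJ(B)-3r}k-d\log\frac32\\
&\ge\frac{\vol(M)}{6\pi}-d\log3-\frac{3r+1}k .
\end{align*}

The representation $\pi_w$ is monomial, with entries that are monomials in $w$. For each $p\ge1$, the sum $\bigoplus_{w^p=1}\pi_w$ is therefore a permutation representation. It is obtained by replacing the variables by the standard generators of a product of copies of $\Z/p$, acting regularly. The function $w\mapsto\mu(\pi_w(T))$ is continuous, so its averages over $\{w^p=1\}$ tend to its integral. Thus $\Lambda(M)$ is at least the left side of the last display. Since $r$ does not depend on $k$, letting $k\to\infty$ proves \eqref{main}. \qed

\section{Proof of Theorem \ref{A}}

We first prove that every admissible $M$ satisfies
\begin{equation}\label{sup}
\sup_{\Gamma}\frac{\log\tor\Gamma}{[G:\Gamma]}\ge\frac{\vol(M)}{6\pi},
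\end{equation}
where $\Gamma$ ranges over finite-index subgroups. We may assume that $\vol(M)>0$, and we may pass to finite covers. By \cite{Ag2,Wi,PW}, we may then assume that $M$ fibers, with monodromy $f:\Sigma\to\Sigma$.

For a connected finite cover $\Sigma'\to\Sigma$, some power $f^a$ has a lift $f'$. Put
\[
\nu(\Sigma')=\frac{\mu(f')}{a\,[\Sigma':\Sigma]} .
\]
Any two such lifts have a common power, so $\nu$ is well defined. The denominator is the degree of the mapping torus of $f'$ over $M$. By \eqref{cyclic}, it suffices to show that $\sup\nu\ge\vol(M)/6\pi$. For closed hyperbolic $M$, this is Theorem \ref{C}.

In the remaining cases, replace $f$ by a power that preserves each piece $\Sigma_i$ of its canonical Nielsen--Thurston decomposition and each boundary circle. We may assume that it is isotopic on each piece to the identity or to a pseudo-Anosov map. The hyperbolic pieces $M_i$ of $M$ are the mapping tori of the pseudo-Anosov pieces.

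Cap each boundary circle of $\Sigma_i$ with a disk containing a cone point of order $n$. For large $n$ this gives a hyperbolic 2-orbifold $\Sigma_i(n)$. If the piece is pseudo-Anosov, Thurston's Dehn surgery theorem shows that the mapping torus of $\Sigma_i(n)$ is a closed hyperbolic orbifold, whose volume tends to $\vol(M_i)$. Apply Theorem \ref{C} to a manifold cover of this orbifold, and remove the preimages of the capping disks from the resulting fiber. Removing disks does not decrease $\mu$.

Given $\epsilon>0$, for a common large $n$ we thus obtain covers $\Sigma_i'\to\Sigma_i$ such that
\[
\nu(\Sigma_i')\ge\frac{\vol(M_i)}{6\pi}-\epsilon,
\]
and such that every boundary circle has degree $n$. For the identity pieces, any manifold cover of $\Sigma_i(n)$ gives a cover with the same boundary degrees.

Take enough copies of each $\Sigma_i'$ to make the total degrees equal, and glue them along boundary circles to form a finite cover of $\Sigma$. A power of $f$ has a lift preserving all components and pieces. By Mayer--Vietoris, the kernel of the map from the homology of the pieces to that of the cover lies in the span of the boundary classes. So $\mu$ of the lift is at least the sum of its values on the pieces. Some component $\Sigma'$ therefore has $\nu(\Sigma')\ge\sum_i\nu(\Sigma_i')$. This proves \eqref{sup}.

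Now put $\Gamma_0=G$. Given $\Gamma_{n-1}$, intersect it with all subgroups of $G$ of index at most $n$, and apply \eqref{sup} to the corresponding cover. Since volume is multiplicative, the intersection contains a finite-index subgroup $\Gamma_n$ with
\[
\frac{\log\tor\Gamma_n}{[G:\Gamma_n]}\ge\frac{\vol(M)}{6\pi}-\frac1n .
\]
By residual finiteness, each $g\ne1$ eventually has no fixed point on $G/\Gamma_n$. So \eqref{upper} applies and gives the limit. \qed

\section{Proof of Theorem \ref{B}}

We isolate a horseshoe in the Markov graph and show that it contributes to the torsion of suitable regular covers.

Pass to a fibered cover with a boundary class $\psi_1$ as in Lemma \ref{entropy}. Let $c>0$ be the maximum of $\psi_1(\gamma)/|\gamma|$ over cycles. A positive multiple $\psi_2$ of $c\phi-\psi_1$ is also a boundary class, and $\phi$ is a positive combination of $\psi_1$ and $\psi_2$.

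\emph{Walls.} For each of these two classes take the splitting \eqref{hnn}. The edges $gC$ of the two Bass--Serre trees will be called \emph{walls}. The assignment $g\tilde v\mapsto gH$ maps the subdivided graph $\tilde D$ equivariantly to the tree. Each edge is either collapsed or crosses one wall, in the positive direction. This has two consequences.
\begin{itemize}
\item The number of distinct walls crossed by a directed path grows at least linearly with its length.
\item If a finite-index subgroup preserves a set of walls, then counting crossings with that set is a nonnegative cocycle on the quotient graph. It represents an integral cohomology class of the subgroup.
\end{itemize}
Fixing $o\in\mathbb H^3$, we also view walls as the sets $gC\cdot o$. These form a locally finite, uniformly quasiconvex family. An edge lies uniformly close to every wall it crosses.

\emph{The horseshoe.} Fix an integer $s$, to be specified below. Choose a directed loop $a$ at a vertex $v$ containing an itinerary that forces an orbit into the interior of a rectangle. Choose distinct directed loops $b_1,\dots,b_s$ at $v$ of equal length. The labels of the loops $ab_i$ are distinct by Lemma \ref{markov}(3), and they have the same positive $\phi$-value. Abelian subgroups of $G$ are cyclic, so no two of these labels commute.

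For large $n$, the labels $x_i$ of the loops $(ab_i)^n$ freely generate a quasiconvex group $F$. Moreover, reduced words trace out quasigeodesics with constants independent of $n$. Let $L\subset\tilde D$ be the union of the $F$-translates of the lifts of these loops at $\tilde v$. Let $\mathcal W$ be the set of walls crossed by $L$. Let $\tilde E$ be the union of all directed paths that start on $L$ and cross only walls in $\mathcal W$.

\begin{lemma}\label{horse}
The graph $E=F\backslash\tilde E$ is finite. Let $T_E$ be its matrix over $\Z F$. If $n$ is large, there are signs $\epsilon_i$ such that, for every finite-dimensional representation $\rho$ of $F$,
\[
\det(1-\rho(T_E))=\det\Bigl(1-\sum_{i=1}^s\epsilon_i\rho(x_i)\Bigr).
\]
\end{lemma}

\begin{proof}
Suppose that one of the defining paths reaches distance $2R$ from $L$, with $R$ large. It has a subpath, of length at least proportional to $R$, that stays at distance at least $R$ from $L$. This subpath is a quasigeodesic, so its nearest-point projection to $L$ has bounded diameter. Each wall that it crosses comes close both to it and to $L$. By quasiconvexity, each such wall meets a ball of bounded radius around the projection. Only boundedly many walls do so. This bounds $R$, so $E$ is finite.

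A cycle of $E$ lifts to a directed line translated forward by some $g\in F$, which we may take to be cyclically reduced. This line fellow-travels the line traced out by $g^\infty$ in $L$, in the same direction and with constants independent of $n$. Height increases along the first line, and it drops by at least $n$ along any letter $x_i^{-1}$ of the second. For large $n$, therefore, $g$ is a positive word and both lines are directed.

Each line codes a $g$-invariant flow line in $\mathbb H^3$. There is only one such flow line, because a lift of a pseudo-Anosov map has at most one fixed point. By the choice of $a$, this periodic orbit meets the interior of a rectangle. Hence it never meets the boundary of the partition, and its coding is unique. So the two lines coincide.

Thus the primitive cycles $\gamma$ of $E$ correspond bijectively to the primitive cyclic positive words in the $x_i$, with the same labels and signs. By the Euler product formula, both determinants are the value at $z=1$ of the polynomial $\prod_\gamma\det(1-\epsilon_\gamma z^{|\gamma|}\rho(\gamma))$.
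\end{proof}

Every edge that starts in $\tilde E$ but does not belong to it crosses a wall outside $\mathcal W$. There are finitely many $F$-orbits of such edges, and of walls in $\mathcal W$. By (G3), there is a finite-index subgroup $G_1\ge F$ such that:
\begin{itemize}
\item $G_1$ retracts onto $F$;
\item $E$ embeds in $G_1\backslash\tilde D$;
\item every such edge crosses a wall outside $G_1\mathcal W$.
\end{itemize}
Let $\chi\in H^1(G_1;\Z)$ count crossings with the walls outside $G_1\mathcal W$.

\emph{A Mahler measure bound.} Let $N$ be any fully invariant finite-index subgroup of $G_1$, and let $T_N$ be the matrix of $N\backslash\tilde D$ over $\Z N$. Let $w$ range over the torus of unitary characters of $H_1(N)/\text{torsion}$. Averaging over $w\mapsto wz^\phi$ shows that
\[
I:=\int\mu(w(T_N))\,dw=\int\log|\det(1-w(T_N))|\,dw .
\]

Now replace $w$ by $wz^\chi$. The determinant becomes a polynomial in $z$, so by Jensen's inequality setting $z=0$ can only decrease the integral. Setting $z=0$ deletes all edges crossing a wall outside $G_1\mathcal W$. The remaining determinant factors over strongly connected components. Each factor contributes a nonnegative integral, by the same averaging over $z^\phi$.

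No remaining edge leaves the preimage of $E$. This preimage consists of $[G_1:NF]$ copies of $(N\cap F)\backslash\tilde E$, permuted by the deck group. Let $\rho_w$ be the representation of $F$ induced from $w|_{N\cap F}$; its dimension is $q=[F:N\cap F]$. By Lemma \ref{horse},
\[
I\ge[G_1:NF]\int\log\Bigl|\det\Bigl(1-\sum_i\epsilon_i\rho_w(x_i)\Bigr)\Bigr|\,dw .
\]

Since $N$ is fully invariant, it retracts onto $N\cap F$. So $w|_{N\cap F}$ is a Haar-distributed character of this free group. Up to simultaneous diagonal conjugation, the matrices $\epsilon_i\rho_w(x_i)$ are therefore permutation matrices whose $sq$ nonzero entries have been replaced by independent uniform phases. Multiplying all phases by $z$ and applying Jensen's inequality again, we see that the last integral is at least $\mathbb E\log|\Phi|$, where $\Phi$ is the determinant of the sum of these matrices.

The polynomial $\Phi$ is linear in the phases of each row. It has one monomial, with coefficient $\pm1$, for each perfect matching of an $s$-regular bipartite multigraph on $q+q$ vertices. The Egorychev--Falikman bound for permanents gives
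\[
\mathbb E|\Phi|^2\ge q!\,(s/q)^q\ge(s/e)^q .
\]
By Ullrich's inequality \cite{Ul}, there is an absolute constant $c_0$ such that
\[
\mathbb E\log\Bigl\|\sum_i w_iv_i\Bigr\|\ge\frac12\log\sum_i\|v_i\|^2-c_0
\]
for independent uniform phases $w_i$ and vectors $v_i$ in a Hilbert space. Apply this to one row at a time, taking as Hilbert space the $L^2$ space of the rows already treated. We obtain
\[
\mathbb E\log|\Phi|\ge\tfrac12\log\mathbb E|\Phi|^2-c_0q\ge q\bigl(\tfrac12\log(s/e)-c_0\bigr).
\]
Choose $s$ at the outset so that the last bracket is at least $2$. Then $I\ge2[G_1:N]$.

\emph{The tower.} Let $N^{(p)}$ be the kernel of $N\to(H_1(N)/\text{torsion})\otimes\Z/p$, and let $f_p$ be the monodromy of the corresponding cover. By Lemma \ref{markov}(1) and the continuity of $\mu$, we have $\mu(f_p)/[N:N^{(p)}]\to I$. Take $p$ large, and then take a long cyclic cover along $\phi$. The resulting subgroup $N'\le N$ is normal in $G_1$, and by \eqref{cyclic} it satisfies $\log\tor N'\ge[G_1:N']$.

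Every finite-index subgroup of $G_1$ contains a fully invariant subgroup of finite index, and hence contains such an $N'$. Choosing these subgroups successively gives a nested chain with trivial intersection. \qed

\begin{thebibliography}{GMRS}
\bibitem[Ag1]{Ag1} I. Agol, Criteria for virtual fibering, J. Topol. 1 (2008).
\bibitem[Ag2]{Ag2} I. Agol, The virtual Haken conjecture (with an appendix by Agol, Groves and Manning), Doc. Math. 18 (2013).
\bibitem[AFW]{AFW} M. Aschenbrenner, S. Friedl, H. Wilton, \emph{3-Manifold Groups}, EMS, 2015.
\bibitem[BV]{BV} N. Bergeron, A. Venkatesh, The asymptotic growth of torsion homology for arithmetic groups, J. Inst. Math. Jussieu 12 (2013).
\bibitem[BW]{BW} N. Bergeron, D. Wise, A boundary criterion for cubulation, Amer. J. Math. 134 (2012).
\bibitem[BS]{BS} R. Bieri, R. Strebel, Almost finitely presented soluble groups, Comment. Math. Helv. 53 (1978).
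\bibitem[Br]{Br} L. G. Brown, Lidskii's theorem in the type II case, in \emph{Geometric Methods in Operator Algebras (Kyoto, 1983)}, Longman, 1986.
\bibitem[FLP]{FLP} A. Fathi, F. Laudenbach, V. Po\'enaru, \emph{Travaux de Thurston sur les surfaces}, Ast\'erisque 66--67 (1979).
\bibitem[FW]{FW} C. Franks, M. Walter, Minimal length in an orbit closure as a semiclassical limit, arXiv:2004.14872.
\bibitem[Fr]{Fr} D. Fried, The geometry of cross sections to flows, Topology 21 (1982).
\bibitem[Fru]{Fru} J. Fruchter, Virtual homological torsion: abundance versus growth in books of $I$-bundles, arXiv:2509.22052.
\bibitem[GMRS]{GMRS} R. Gitik, M. Mitra, E. Rips, M. Sageev, Widths of subgroups, Trans. Amer. Math. Soc. 350 (1998).
\bibitem[Guo]{Guo} Q. Guo, Cofinal towers with vanishing homology torsion, arXiv:2608.06601.
\bibitem[Gu]{Gu} L. Gurvits, Classical complexity and quantum entanglement, J. Comput. System Sci. 69 (2004).
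\bibitem[Ha]{Ha} A. Hadari, Homological eigenvalues of lifts of pseudo-Anosov mapping classes to finite covers, Geom. Topol. 24 (2020).
\bibitem[HW]{HW} F. Haglund, D. Wise, Special cube complexes, Geom. Funct. Anal. 17 (2008).
\bibitem[Le1]{Le1} T. L\^e, Homology torsion growth and Mahler measure, Comment. Math. Helv. 89 (2014); arXiv:1010.4199.
\bibitem[Le2]{Le2} T. L\^e, Growth of homology torsion in finite coverings and hyperbolic volume, Ann. Inst. Fourier 68 (2018); numbering as in arXiv:1412.7758.
\bibitem[Li1]{Li1} Y. Liu, Immersing quasi-Fuchsian surfaces of odd Euler characteristic in closed hyperbolic 3-manifolds, arXiv:1603.07069.
\bibitem[Li2]{Li2} Y. Liu, Virtual homological spectral radii for automorphisms of surfaces, J. Amer. Math. Soc. 33 (2020).
\bibitem[Lu1]{Lu1} W. L\"uck, \emph{$L^2$-Invariants: Theory and Applications to Geometry and $K$-Theory}, Springer, 2002.
\bibitem[Lu2]{Lu2} W. L\"uck, Approximating $L^2$-invariants and homology growth, Geom. Funct. Anal. 23 (2013).
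\bibitem[Mi]{Mi} A. Minasyan, Separable subsets of GFERF negatively curved groups, J. Algebra 304 (2006).
\bibitem[Po]{Po} J. Porti, Mayberry--Murasugi's formula for links in homology 3-spheres, Proc. Amer. Math. Soc. 132 (2004).
\bibitem[PW]{PW} P. Przytycki, D. Wise, Mixed 3-manifolds are virtually special, J. Amer. Math. Soc. 31 (2018).
\bibitem[Ru]{Ru} C. G. Rudd, Filling 1-cycles, 2-cycle complexity, and torsion growth, arXiv:2607.13736.
\bibitem[SW]{SW} D. Silver, S. Williams, Mahler measure, links and homology growth, Topology 41 (2002).
\bibitem[Ul]{Ul} D. Ullrich, An extension of the Kahane--Khinchine inequality in a Banach space, Israel J. Math. 62 (1988).
\bibitem[Wi]{Wi} D. Wise, \emph{The Structure of Groups with a Quasiconvex Hierarchy}, Princeton, 2021.
\bibitem[Zh]{Zh} S. Zhang, Geometric reductivity at Archimedean places, Internat. Math. Res. Notices (1994).
\end{thebibliography}

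\end{document}
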